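\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\er}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\data}{\mathrm{data}}
\newcommand{\mo}{m_{\mathrm{odd}}}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\A}{\mathcal A}

\title[Gradient potential estimates for all $p>1$]{Gradient potential estimates for all $p>1$:\\ systems, rough coefficients and cancellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

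\begin{document}

\begin{abstract}
We prove the pointwise Riesz potential bound for the gradient of solutions to $p$-Laplacean type equations and systems with measure data in the whole range $1<p<\infty$. The coefficients need only have Dini mean oscillation at the point considered. For smooth structures the Riesz potential can be replaced by a smaller potential, which detects cancellations in the datum.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns pointwise gradient bounds for solutions to
\begin{equation}\label{eq}
-\divo a(x,Du)=\mu\qquad\text{in }\Omega\subset\er^n,\qquad u\colon\Omega\to\er^N,
\end{equation}
where $n\ge2$, $\mu$ is an $\er^N$-valued Radon measure, and the model is $a(x,z)=|z|^{p-2}z$. Duzaar \& Mingione \cite[Theorem 1.1]{DM} bounded $|Du|$ by the Wolff potential ${\bf W}^\mu_{1/p,p}$ when $N=1$, $p\ge2$, and the coefficients have a modulus of continuity whose $2/p$-th power is Dini; for $p=2$ see also \cite{Mi}. Kuusi \& Mingione \cite{KM13,KM14} then bounded $|Du|^{p-1}$ by the Riesz potential, which is a better estimate. Scalar equations with $p<2$ were treated by Duzaar \& Mingione \cite{DM2}, Dong \& Zhu \cite{DZ} and Nguyen \& Phuc \cite{NP}; for Orlicz growth see \cite{Ba,LZ}. For systems the Riesz bound is known in the superquadratic case, by Kuusi \& Mingione \cite{KM18} and by Chlebicka, Kim \& Weidner \cite{CKW}.

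We go beyond these results in three directions.
\begin{itemize}
\item We obtain the Riesz bound for {\em systems with $1<p<2$}, and more generally for Orlicz growth with arbitrary indices. To our knowledge this case was open.
\item The coefficients need only have {\em Dini mean oscillation in $L^1$, at one point}. The $L^1$ condition, uniformly in the point, is that of Dong \& Kim \cite{DK} for linear equations. For $p\neq2$ the results we know require uniform oscillation bounds in $L^2$ (Xu \& Zhao \cite{XZ}) or in $L^{2+\ep}$ (H\"ast\"o, Lee \& Ok \cite{HLO}; Lee \& Ok \cite{LO}). The exponent $1$ cannot be lowered.
\item We replace the Riesz potential by a {\em smaller potential}. This improves the known estimate already for the scalar $p$-Laplacean.
\end{itemize}

\subsection{Assumptions}
Fix $1<p_0\le2\le p_1$. Let $\mathcal G$ be the class of $g\colon[0,\infty)\to[0,\infty)$, vanishing exactly at $0$, such that $g(t)/t^{p_0-1}$ is non-decreasing and $g(t)/t^{p_1-1}$ is non-increasing. Put $G(t):=\int_0^tg$ and $\M:=\er^{N\times n}$. The field $a\colon\Omega\times\M\to\M$ is Carath\'eodory regular and locally Lipschitz in $z\ne0$. For some $g\in\mathcal G$, $L\ge1$ and $\kappa\ge0$ it satisfies
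\begin{equation}\label{asp}
|a_z(x,z)|\le L\frac{g(|z|)}{|z|},\qquad \langle a_z(x,z)\xi,\xi\rangle\ge \frac{g(|z|)}{L|z|}|\xi|^2,\qquad |a(x,0)|\le L\kappa
\end{equation}
for all $x$, $\xi$ and a.e.\ $z$. We consider two cases, each with an exponent $\sigma$.
\begin{itemize}
\item[(A)] $N=1$, and nothing else is assumed. Here $\sigma:=2$.
\item[(B)] $N\ge1$, the field is $C^1$ in $z\ne0$, and for some $\beta\in(0,1]$
\begin{equation}\label{hol}
|a_z(x,z')-a_z(x,z)|\le L\frac{g(|z|)}{|z|}\Big(\frac{|z'-z|}{|z|}\Big)^{\beta}\qquad\text{if }|z'-z|\le|z|/2 .
\end{equation}
If $N>1$ we also assume the Uhlenbeck structure
\begin{equation}\label{uhl}
a(x,z)=h(x,|zS(x)|)\,\frac{zS(x)S(x)^T}{|zS(x)|},
\end{equation}
with $h$ scalar, $S(x)\in\er^{n\times n}$ and $|S|,|S^{-1}|\le L$. Here $\sigma:=1$.
\end{itemize}
We write $\data:=(n,N,p_0,p_1,L,\beta)$, with $\beta:=1$ in case (A). The $p$-Laplacean system falls under (B) for every $p>1$, with $g(t)=t^{p-1}$ and $\kappa=0$.

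No continuity in $x$ is assumed. For a ball $B$ we set
\[
d(x,y):=\sup_{z\ne0}\frac{|a(x,z)-a(y,z)|}{g(|z|)+\kappa},\qquad
\omega_\sigma(B):=\Big(\fint_B\fint_B d(x,y)^\sigma\,dx\,dy\Big)^{1/\sigma}.
\]
For $a=\mathfrak c(x)|z|^{p-2}z$ this is equivalent to the $L^\sigma$ mean oscillation of $\mathfrak c$. With $m(B):=r^{1-n}|\mu|(B)$ for a ball of radius $r$, we define
\[
\bI(x_0,R):=\int_0^Rm(B(x_0,\vr))\frac{d\vr}{\vr},\qquad
\bD(x_0,R):=\int_0^R\omega_\sigma(B(x_0,\vr))\frac{d\vr}{\vr}.
\]
Thus $\bI$ is the truncated Riesz potential of $|\mu|$. Throughout, $F:=a(x,Du)$ denotes the flux.

An {\em energy solution} is a distributional solution $u\in W^{1,G}_{\loc}(\Omega;\er^N)$. A {\em SOLA} (solution obtained as limit of approximations) is an a.e.\ approximately differentiable map $u$, with approximate gradient $Du$, for which there are energy solutions $u_k$ with data $\mu_k\rightharpoonup\mu$ such that $u_k\to u$ a.e.\ and
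\begin{equation}\label{sola}
a(\cdot,Du_k)\to F\ \text{ in }L^1_{\loc},\qquad \limsup_k|\mu_k|(\overline B)\le|\mu|(\overline B)\quad\text{for all balls }B\Subset\Omega .
\end{equation}
Energy solutions are SOLA. So are the solutions of Dirichlet problems built in \cite{BG,DHM} by mollifying $\mu$.

\subsection{The Riesz potential estimate}

\begin{theorem}[Linear potential gradient bound]\label{T1}
Let $u$ be a SOLA to \eqref{eq} under \eqref{asp}, in case {\rm(A)} or {\rm(B)}, and let $\gamma\in(0,1]$. There is $c\equiv c(\data,\gamma)$ such that, whenever $B(x_0,R)\Subset\Omega$ and $0<\vr\le R/4$,
\begin{equation}\label{main}
\fint_{B(x_0,\vr)}g(|Du|)\,dx\le c\,e^{c\bD(x_0,R)}\Big[\Big(\fint_{B(x_0,R)}g(|Du|)^\gamma dx\Big)^{1/\gamma}+\kappa+\bI(x_0,R)\Big].
\end{equation}
In particular the right-hand side bounds $g(|Du(x_0)|)$ at every point $x_0$ of approximate continuity of $Du$.
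\end{theorem}

Theorem 1.1 of \cite{DM} follows from case (A), with $g(t)=(t^2+s^2)^{(p-2)/2}t$, $\kappa=s^{p-1}$ and $\gamma=1/(p-1)$. Indeed $\bI(x_0,R)^{1/(p-1)}\le c{\bf W}^\mu_{1/p,p}(x_0,2R)$ for $p\ge2$, and the Dini condition of \cite{DM} gives $\bD\le1$ for small $R$.

\begin{cor}[The $p$-Laplacean system]
Let $1<p<\infty$ and $N\ge1$, and let $u$ be a SOLA to $-\divo(|Du|^{p-2}Du)=\mu$. For a.e.\ $x_0$ and every $B(x_0,R)\Subset\Omega$,
\[
|Du(x_0)|^{p-1}\le c\,\bI(x_0,R)+c\fint_{B(x_0,R)}|Du|^{p-1}dx,\qquad c\equiv c(n,N,p).
\]
\end{cor}

\subsection{A smaller potential}
For $B=B(x_0,r)$ let
\[
\mo(B):=\sup\Big\{r^{-n}\!\int\varphi\cdot d\mu:\ \varphi\in C_c^\infty(B;\er^N),\ |D\varphi|\le1,\ \varphi(2x_0-x)=-\varphi(x)\Big\}.
\]
Clearly $\mo\le m$. This quantity vanishes if $\mu$ is even about $x_0$, and it is small if $\mu$ oscillates rapidly. With the exponent $q\equiv q(\data)>1$ fixed in \eqref{expo} below, we put
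\[
\bP(x_0,R):=\int_0^R\mo(B(x_0,\vr))\frac{d\vr}{\vr}+\Big(\int_0^Rm(B(x_0,\vr))^q\frac{d\vr}{\vr}\Big)^{1/q}.
\]

\begin{theorem}[Gradient bound with cancellations]\label{T2}
In case {\rm(B)}, Theorem \ref{T1} holds with $\bP(x_0,R)$ in place of $\bI(x_0,R)$.
\end{theorem}

One has $\bP(x_0,R)\le c\,\bI(x_0,2R)$, and $\bP$ can be bounded while $\bI$ is infinite (Remark \ref{R2}). The pairing of a cancellation condition with a weaker size condition recalls the work of Maz'ya \& McOwen \cite{MM} on the coefficients of linear equations. Cancellations of another kind are detected by the estimates of \cite{BCDKS}, which concern data $\divo f$ with $f\in L^{p'}$.

\subsection{Fine properties}
In what follows $\bQ$ stands for $\bI$ or, in case (B), for either of $\bI$ and $\bP$.

\begin{theorem}[Lebesgue points and continuity]\label{T3}
In the setting of Theorem \ref{T1} let $\kappa=0$. If $(\bD+\bQ)(x_0,R)<\infty$ for some $R>0$, then $x_0$ is a Lebesgue point of $F$. If $(\bD+\bQ)(\cdot,R)\to0$ locally uniformly as $R\to0$, then $F$ has a continuous representative.
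\end{theorem}

\begin{theorem}[Linear excess decay]\label{T4}
In the setting of Theorem \ref{T1} let $a$ be independent of $x$. There are $\alpha_0\in(0,1)$ and $c$, depending only on $\data$, such that for balls $B_\vr\subset B_R\Subset\Omega$ centred at $x_0$
\begin{equation}\label{decay}
\fint_{B_\vr}|F-(F)_{B_\vr}|\,dx\le c\Big(\frac\vr R\Big)^{\alpha_0}\fint_{B_R}|F-(F)_{B_R}|\,dx+c\Big(\frac R\vr\Big)^{n-1}m(B_R).
\end{equation}
If $\bI(x_0,R)<\infty$, then $x_0$ is a Lebesgue point of $F$ and
\begin{equation}\label{osc}
|F(x_0)-(F)_{B_R}|\le c\fint_{B_R}|F-(F)_{B_R}|\,dx+c\,\bI(x_0,R).
\end{equation}
\end{theorem}

For $p$-Laplacean systems with $p\ge2$, oscillation estimates of the type \eqref{osc} are in \cite{KM18}. Closely related estimates for the flux of scalar equations are in \cite{AKM,DKM}.

We leave some questions open. We do not know whether $\sigma=2$ can be lowered in case (A), or whether \eqref{hol} can be dropped for systems. We have not optimized $q$, and we do not treat the parabolic estimates of \cite{DM}.

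\subsection{Plan of the paper}
For $p$ close to $1$ solutions need not lie in $W^{1,1}$, so we work with the flux. Section \ref{S3} proves a compactness theorem which assumes only an $L^1$ bound on $F$. It uses the truncation method of \cite{BG} and its vectorial form from \cite{DHM}, and it replaces the $p$-harmonic approximation lemma of \cite{KM18}.

Section \ref{S4} contains the main new step. When $F$ is close to a non-zero constant, we apply the compactness theorem on stopping-time balls, in the spirit of \cite{CP}. This shows that the set where $F$ is far from that constant contributes negligibly to the excess. A Lipschitz truncation, as in \cite{AF}, then makes the system linear.

Section \ref{S5} iterates two excess functionals together. One is in $L^q$ and is only $q$-summable over the scales. The other is in $L^{1/2}$, as in \cite{DK}, and is summable. The alternative between degenerate and non-degenerate scales and the exit time argument come from \cite{KM13,KM18}. Section \ref{S6} passes to SOLA, and Section \ref{S7} gives examples.

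\section{Notations and basic preliminaries}

Constants $c\ge1$ depend only on $\data$ unless otherwise stated, and $\approx$ means comparability up to such constants. We write $tB$ for the concentric dilate of a ball, $(f)_B$ for an average, $n':=n/(n-1)$, and
\[
E_t(f;B):=\inf_{\zeta\in\M}\Big(\fint_B|f-\zeta|^t\,dx\Big)^{1/t}.
\]
For $t\ge1$, choosing $\zeta=(f)_B$ loses at most a factor $2$. We fix the exponents
\begin{equation}\label{expo}
\chi:=\frac{p_0-1}{(n-1)p_1},\qquad q_1:=1+\frac{\chi}{4p_1},\qquad q:=1+\min\Big\{\beta,\frac\chi{8p_1}\Big\},
\end{equation}
so that $1<q<q_1<\min\{n',p_1/(p_1-1)\}$.

Let $G^*$ be the Young conjugate of $G$. We freely use $G^*(g(t))\approx G(t)\approx tg(t)$ and $st\le\ep G(t)+c_\ep G^*(s)$. We call $g$ {\em normalized} if $g(1)=1$; then $t^{p_0-1}\le g(t)\le t^{p_1-1}$ for $t\ge1$. Integrating \eqref{asp} along segments gives, with $t=|z|+|z'|$ (see \cite{DE}),
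\begin{equation}\label{mon}
\begin{gathered}
|a(x,z)-a(x,z')|\le c\,\frac{g(t)}t|z-z'|,\\
\langle a(x,z)-a(x,z'),z-z'\rangle\ge\frac{g(t)}{ct}|z-z'|^2 .
\end{gathered}
\end{equation}
Hence $a(x,\cdot)$ is bijective, $d\le c$, and $|F|+\kappa\approx g(|Du|)+\kappa$. By mollification, an energy solution satisfies
\begin{equation}\label{test}
\Big|\int\langle F,D\varphi\rangle\,dx\Big|\le\|\varphi\|_\infty|\mu|(B)
\end{equation}
for every bounded $\varphi\in W^{1,G}$ with compact support in $B$.

{\em Scaling.} Given $B=B(x_0,r)$ and $\lambda=g(t)>0$, replace $u$, $a$, $g$ by
\[
u(x_0+r\,\cdot)/(rt),\qquad a(x_0+r\,\cdot,t\,\cdot)/\lambda,\qquad g(t\,\cdot)/\lambda .
\]
Then $B$ becomes $B_1$ and $g$ is normalized. The quantities $F,\kappa,m,\mo$ are divided by $\lambda$, while $\data$ and $\omega_\sigma$ do not change.

{\em Limits of fields.} Let $b_j$ be $x$-independent fields as in (A) or (B), relative to normalized $g_j$ and with $\kappa\le1$. By \eqref{mon} and Ascoli's theorem, a subsequence of $(g_j,b_j)$ converges locally uniformly. The limit satisfies the same assumptions, since \eqref{asp} is stable under weak$^*$ convergence of the derivatives.

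The only non-linear regularity result we quote is the following.

\begin{theorem}[\cite{Li,DSV}]\label{hom}
Let $g$ be normalized and let $b$ be an $x$-independent field as in {\rm(A)} or {\rm(B)}, with $\kappa\le1$. Let $v\in W^{1,G}(B_{5/8})$ solve $\divo b(Dv)=0$, with $\int G(|Dv|)\,dx\le K$. Then $\|b(Dv)\|_{C^{0,\alpha}(B_{1/2})}\le c(\data,K)$ for some $\alpha\equiv\alpha(\data)\in(0,1)$.
\end{theorem}

For $N=1$ this is the gradient estimate of Lieberman \cite[Theorem 1.7 and Lemma 5.1]{Li}, combined with \eqref{mon}. To reduce Lipschitz fields to $C^1$ ones, replace $g$ by a comparable smooth function and $b$ by $b_\ep(z):=\int b(z+\ep|z|y)\phi(y)\,dy$, with $\phi$ a mollifier. This field satisfies \eqref{asp} uniformly for small $\ep$, and $|b_\ep-b|\le c\ep g(|z|)$. By \eqref{mon}, the corresponding solutions with boundary values $v$ converge to $v$.

For $N>1$, the map $y\mapsto v(Sy)$ minimizes $\int\Phi(|D\cdot|)$, where $\Phi'=h$. Evaluating \eqref{asp} and \eqref{hol} along rays gives $th'(t)\approx h(t)\approx g(t)$, as well as the H\"older condition on $\Phi''$ required in \cite[Assumption 2.2]{DSV}. Then \cite[Lemma 5.8 and Theorem 6.4]{DSV} apply.

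\begin{lemma}\label{lin}
Let $\A$ be a constant tensor with $|\A|\le K$ and $\langle\A\xi,\xi\rangle\ge|\xi|^2/K$. Let $W=\A Dw+Y$ in $B_1$, with $w$ Lipschitz and $Y\in L^q$, and let $-\divo W=\nu$ be a finite measure. Put $\|\nu\|_*:=\sup\{\int\varphi\cdot d\nu:\varphi\in C_c^\infty(B_1),\ |D\varphi|\le1\}$. For $t\le1/4$, with $c\equiv c(\data,K)$,
\begin{align*}
E_q(W;B_t)&\le ct\,E_q(W;B_1)+ct^{-n}\big(\|Y\|_{L^q}+|\nu|(B_1)\big),\\
E_{1/2}(W;B_t)&\le ct\,E_{1/2}(W;B_1)+ct^{-2n}\big(\|Y\|_{L^1}+\|\nu\|_*\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the fundamental matrix of $-\divo\A D$. Extend $\nu$ and $Y$ by zero and set $w_1:=\mathcal K*(\nu+\divo Y)$. Since $q<n'$, Calder\'on--Zygmund theory gives $\|Dw_1\|_{L^q(B_1)}\le c\|Y\|_{L^q}+c|\nu|(B_1)$. The map $w-w_1$ solves the homogeneous system, and so does its difference with any affine map. Therefore $H:=\A D(w-w_1)$ satisfies
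\[
\operatorname{osc}_{B_t}H\le ct\,E_s(H;B_{3/4})\qquad\text{for }s\in\{1/2,q\}.
\]
As $W=H+\A Dw_1+Y$, the first inequality follows.

For the second, the Hahn--Banach theorem gives a matrix-valued measure $M$ with $-\divo M=\nu$ and $|M|(B_1)\le\|\nu\|_*$. Mollify $W,w,Y,M$, and repeat the argument with $w_1:=\mathcal K*\divo(\eta(Y-M))$, where $\eta\in C_c^\infty(B_{7/8})$ equals $1$ on $B_{3/4}$. The weak $(1,1)$ inequality gives $\|Dw_1\|_{L^{1/2}(B_1)}\le c\|Y\|_{L^1}+c\|\nu\|_*$. Finally remove the mollification.
\end{proof}

The next lemma is a standard absorption device; compare \cite{GM}.

\begin{lemma}\label{abs}
Let $X\in L^q(B_*)$ and $\gamma\in(0,1]$. There is $\ep\equiv\ep(n,\gamma)>0$ with the following property. If
\[
\Big(\fint_{B/2}|X|^q\Big)^{1/q}\le\ep\Big(\fint_B|X|^q\Big)^{1/q}+K\Big[\Big(\fint_B|X|^\gamma\Big)^{1/\gamma}+m(B)+\kappa\Big]
\]
for all balls $B\subset B_*$, then the inequality holds for $B=B_*$ with $\ep$ replaced by $0$ and $K$ by $c(n,\gamma)K$.
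\end{lemma}

\begin{proof}
Take $B_*=B_1$. Let $\Sigma<\infty$ be the supremum of $r^{n/\gamma}(\fint_{B(x,r/2)}|X|^q)^{1/q}$ over all $B(x,r)\subset B_1$. Cover $B(x,r/2)$ by $c(n)$ balls $B(x_i,r/8)$ centred in it, and apply the hypothesis on $B(x_i,r/4)$. Since $B(x_i,r/2)\subset B_1$, we get $\Sigma\le c\ep\Sigma+cK[\|X\|_{L^\gamma(B_1)}+m(B_1)+\kappa]$.
\end{proof}

\section{Compactness below the natural growth exponent}\label{S3}

In Sections \ref{S31} and \ref{S32}, $g$ is normalized and constants may also depend on a parameter $K\ge1$.

\subsection{Level set estimates}\label{S31}
Let $\mathcal T(B)$ be the set of measurable $u\colon B\to\er^N$ such that $\Theta\circ u\in W^{1,1}(B)$ for every compactly supported Lipschitz map $\Theta$. Fix $\Theta_1\in C_c^\infty$ equal to the identity on the unit ball, and put $\Theta_k:=k\Theta_1(\cdot/k)$. By locality of weak derivatives, setting $Du:=D(\Theta_k\circ u)$ on $\{|u|<k\}$ defines $Du$ a.e.

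Let $B$ have radius in $[1/2,1]$, and let $f\in W^{1,1}(B)$ be non-negative, bounded, and zero on a set of measure at least $1/K$. Then
\begin{equation}\label{sob}
\|G(f)\|_{L^{n'}(B)}\le c\int_BG(|Df|)\,dx .
\end{equation}
Indeed, the Sobolev--Poincar\'e and Young inequalities bound the left side by $c\int g(f)|Df|\le\ep\int G(f)+c_\ep\int G(|Df|)$, and the first term can be absorbed.

\begin{lemma}\label{level}
Let $B$ be as above, $u\in\mathcal T(B)$ and $\vartheta\in[0,1]$. Assume that
\begin{equation}\label{lev}
|\{|u|\le K\}|\ge1/K,\qquad\int_{\{|u|<k\}}G(|Du|)\,dx\le Kk^{1-\vartheta}\quad\text{for }k\ge1 .
\end{equation}
Then, for $k\ge1$,
\[
\int_{\{|u|\ge k\}}\big(1+g(|Du|)\big)dx\le ck^{-\vartheta-\chi},\qquad\int_Bg(|Du|)^{q_1}dx\le c .
\]
\end{lemma}

\begin{proof}
For $k\ge2K$ apply \eqref{sob} to $f=(\min\{|u|,k\}-K)_+$. This gives $|\{|u|\ge k\}|\le ck^{-\vartheta}g(k)^{-n'}$, an inequality which is trivial for $1\le k\le2K$. Put $t:=k^{1+\chi}$. Since $g(|Du|)\le g(t)+cG(|Du|)/t$ and $g(t)\le k^{\chi(p_1-1)}g(k)$,
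\[
\int_{\{k\le|u|<2k\}}\big(1+g(|Du|)\big)dx\le ck^{\chi(p_1-1)-\frac{p_0-1}{n-1}-\vartheta}+\frac{ck^{1-\vartheta}}{t}\le ck^{-\vartheta-\chi}.
\]
Dyadic summation proves the first claim, and also that $\int_Bg(|Du|)\le c$. Next, for $t\ge1$ and $k=\sqrt t$,
\[
\int_{\{|Du|>t\}}g(|Du|)\,dx\le ck^{-\chi}+ck/t\le ct^{-\chi/2}.
\]
So the integral of $g(|Du|)$ over $\{g(|Du|)>s\}$ is at most $cs^{-\chi/(2p_1)}$ for $s\ge1$. Integrating against $s^{q_1-2}ds$ gives the second claim.
\end{proof}

We call a Carath\'eodory field $b$ on $B_1\times\M$ {\em $g$-admissible} if it is monotone in $z$, if
\begin{gather*}
|b(x,z)-b(x,0)|\le Kg(|z|),\qquad\langle b(x,z)-b(x,0),z\rangle\ge G(|z|)/K,\\
\int_{B_1}G^*(|b(x,0)|)\,dx\le K,
\end{gather*}
and if, when $N>1$,
\begin{equation}\label{landes}
\langle b(x,z),Pz\rangle\ge0\quad\text{for every orthogonal projection $P$ of }\er^N .
\end{equation}
When $\kappa\le1$, the field $a$ is admissible with $K\equiv K(\data)$. Indeed, under \eqref{uhl} we have $\langle a,Pz\rangle=h\,|PzS|^2/|zS|$.

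Let $T_k(y):=y\min\{1,k/|y|\}$. For a Sobolev map $w$ we have $DT_k(w)=Dw$ a.e.\ on $\{|w|<k\}$. Elsewhere $DT_k(w)=(k/|w|)P_wDw$ a.e., where $P_w$ is the projection onto $w^\perp$. In particular $P_w=0$ if $N=1$.

\begin{lemma}\label{basic}
Let $b$ be $g$-admissible and $u\in W^{1,G}(B_1)$. Suppose $F=b(x,Du)$ satisfies $-\divo F=\mu$ and $\|F\|_{L^1(B_1)}+|\mu|(B_1)\le K$. Then there is $u_0\in\er^N$ such that $u-u_0$ satisfies \eqref{lev} on $B_{3/4}$, with $\vartheta=0$ and with a constant $c$ in place of $K$. Consequently
\begin{equation}\label{bas}
\|F\|_{L^{q_1}(B_{3/4})}\le c,\qquad|B_{3/4}\cap\{|u-u_0|\ge k\}|\le ck^{-\chi}\quad\text{for }k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_0\in\er^N$ be arbitrary, and let $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$. Use $\eta T_k(u-u_0)$ in \eqref{test}. By \eqref{landes} and Young's inequality,
\begin{equation}\label{cacc}
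\int_{\{|u-u_0|<k\}}\eta G(|Du|)\,dx\le c+ck|\mu|(B_1)+c\int\min\{|u-u_0|,k\}|F||D\eta|\,dx .
\end{equation}
This gives the second condition in \eqref{lev} for {\em every} $u_0$.

To choose $u_0$, consider the concentration function
\[
\pi(k):=\sup_{y\in\er^N}\frac{|B_{3/4}\cap\{|u-y|<k\}|}{|B_{3/4}|}.
\]
A covering of balls in $\er^N$ gives $\pi(2k)\le5^N\pi(k)$, and $\pi(k)\to1$ as $k\to\infty$. Let $k$ be the first of the numbers $1,2,4,\dots$ with $\pi(k)>25^{-N}/2$, and let $u_0$ be a point $y$ realizing this strict inequality. If $k>1$, then $\pi(2k)\le25^N\pi(k/2)\le1/2$. So $f:=(\min\{|u-u_0|,2k\}-k)_+$ vanishes on a fixed portion of $B_{3/4}$ and equals $k$ on at least half of it. By \eqref{sob} and \eqref{cacc} we get $G(k)\le ck$, whence $k\le c$. This is the first condition in \eqref{lev}.

Finally \eqref{bas} follows from Lemma \ref{level}, because $s^{q_1}\le c(1+G^*(s))$.
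\end{proof}

\subsection{The compactness theorem}\label{S32}

\begin{theorem}\label{comp}
Let $g_j\in\mathcal G$ be normalized, with $g_j\to g$ locally uniformly. Let $b_j$ be $g_j$-admissible with a fixed $K$, and let the functions $G_j^*(|b_j(\cdot,0)|)$ be equi-integrable. Let $b\colon\M\to\M$ be continuous and strictly monotone, and assume that
\[
\sup_{|z|\le M}|b_j(\cdot,z)-b(z)|\to0\quad\text{in measure, for every }M .
\]
Let $u_j\in W^{1,G_j}(B_1)$ and $F_j=b_j(x,Du_j)$ satisfy $-\divo F_j=\mu_j$, with $\|F_j\|_{L^1(B_1)}\le K$ and $|\mu_j|(B_1)\to0$. Then, along a subsequence, $F_j\to b(Dv)$ in $L^q(B_{5/8})$, where $v\in W^{1,G}(B_{5/8})$ satisfies
\[
\divo b(Dv)=0,\qquad\int_{B_{5/8}}G(|Dv|)\,dx\le c(\data,K).
\]
\end{theorem}

\begin{proof}
{\em Step 1: The limit map.} Subtract from $u_j$ the constants given by Lemma \ref{basic}. For each compactly supported Lipschitz $\Theta$, the maps $\Theta\circ u_j$ are bounded in $W^{1,p_0}(B_{3/4})$. By Rellich's theorem and \eqref{bas}, a subsequence converges a.e.\ in $B_{3/4}$ to some $v\in\mathcal T(B_{3/4})$. Moreover $D(\Theta_k\circ u_j)\rightharpoonup D(\Theta_k\circ v)$ weakly in $L^{p_0}$ for each $k$.

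{\em Step 2: $Du_j\to Dv$ in measure on $B_{2/3}$.} By the Lusin property of Sobolev maps, there is $\phi\in C^1(\overline B_1;\er^N)$ such that $Z:=B_{2/3}\cap\{v=\phi,\ Dv=D\phi\}$ fills $B_{2/3}$ up to a set of arbitrarily small measure. It suffices to prove the convergence on $Z$. Put $w_j:=u_j-\phi$ and $w:=v-\phi$. Take $\eta\in C_c^\infty(B_{3/4})$ with $0\le\eta\le1$ and $\eta=1$ on $B_{2/3}$. We let $\delta\in(0,1)$ range over the values with $|\{|w|=\delta\}|=0$.

Testing with $\eta T_\delta(w_j)$ and using \eqref{landes}, we find
\[
\int_{\{|w_j|<\delta\}}\eta\langle F_j,Dw_j\rangle\,dx\le c\delta+\|D\phi\|_\infty\int_{\{|w_j|\ge\delta\}}\eta|F_j|\frac{\delta}{|w_j|}\,dx .
\]
The $F_j$ are bounded in $L^{q_1}(B_{3/4})$. By H\"older's inequality and dominated convergence, the right side tends to $0$ if we let first $j\to\infty$ and then $\delta\to0$.

Next, $\int_{\{|w_j|<\delta\}}\eta\,G_j(|Dw_j|)$ is bounded. The functions $G_j^*(|b_j(x,D\phi)-b(D\phi)|)$ are equi-integrable and tend to $0$ in measure, hence in $L^1$. Young's inequality and the weak convergence of Step 1 therefore give
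\[
\lim_{j}\int_{\{|w_j|<\delta\}}\eta\langle b_j(x,D\phi),Dw_j\rangle\,dx=\int_{\{|w|<\delta\}}\eta\langle b(D\phi),Dw\rangle\,dx .
\]
This tends to $0$ with $\delta$, as $Dw=0$ a.e.\ on $\{w=0\}$. Hence $\mathfrak e_j:=\langle b_j(x,Du_j)-b_j(x,D\phi),Dw_j\rangle\ge0$ satisfies
\[
\lim_{\delta\to0}\limsup_j\int_{\{|w_j|<\delta\}}\eta\,\mathfrak e_j\,dx=0 .
\]
Since $w_j\to0$ a.e.\ on $Z$, it follows that $\mathfrak e_j\to0$ in measure on $Z$. The $Du_j$ are bounded in measure by Lemma \ref{level}. The convergence of $b_j$ and the strict monotonicity of $b$ then give $Du_j\to D\phi=Dv$ in measure on $Z$.

By \eqref{bas} and Vitali's theorem, $F_j\to b(Dv)$ in $L^q(B_{2/3})$. In particular $\divo b(Dv)=0$ there.

{\em Step 3: The limit has finite energy.} We have $|b(z)|\le c(1+g(|z|))$. By Fatou's lemma and \eqref{bas}, $v$ satisfies \eqref{lev} with $\vartheta=0$ on every $B_r$, $5/8\le r\le2/3$. Passing to the limit in \eqref{cacc} gives, for cut-off functions $\eta\in C_c^\infty(B_{2/3})$,
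\[
\int_{\{|v|<k\}}\eta G(|Dv|)\,dx\le c+c\int_0^k\int_{\{|v|>t\}}\big(1+g(|Dv|)\big)|D\eta|\,dx\,dt .
\]
Fix an integer $l\ge2/\chi$, and suppose that \eqref{lev} holds on $B_r$ with $\vartheta=i/l<1$. By Lemma \ref{level}, for $\eta$ supported in $B_r$ the right side is at most
\[
c_\eta\Big(1+\int_1^kt^{-\vartheta-\chi}dt\Big)\le c_\eta k^{1-(i+1)/l}.
\]
So \eqref{lev} holds with $\vartheta=(i+1)/l$ on any smaller ball. After $l$ steps we reach $\vartheta=1$ on $B_{5/8}$, that is, $\int_{B_{5/8}}G(|Dv|)\le c$. Poincar\'e's inequality for $\min\{|v|,k\}$ gives $v\in L^1$. Letting $k\to\infty$ in $\Theta_k\circ v$ then shows that $v\in W^{1,G}(B_{5/8})$.
\end{proof}

\subsection{Consequences}
From here to the end of Section \ref{S5}, $u$ is an energy solution to \eqref{eq} and all balls are compactly contained in $\Omega$.

\begin{prop}\label{app}
For every $\ep>0$ there is $\delta\equiv\delta(\data,\ep)\in(0,1)$ with the following property. Let $B$ have radius $r$, let $\lambda>0$, and assume
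\begin{equation}\label{small}
\fint_B|F|\,dx\le\lambda,\qquad\kappa\le\lambda,\qquad m(B)\le\delta\lambda,\qquad\omega_1(B)\le\delta .
\end{equation}
Then there is $H\colon B/2\to\M$ with $r^\alpha[H]_{C^{0,\alpha}}\le c_0\lambda$ and $(\fint_{B/2}|F-H|^q)^{1/q}\le\ep\lambda$. Here $c_0\equiv c_0(\data)$ does not depend on $\ep$.
\end{prop}

\begin{proof}
Scale to $B=B_1$ and $\lambda=g(1)=1$. Let $c_0$ be the bound that results from Theorems \ref{comp} and \ref{hom}. If the claim fails for some $\ep$, there are counterexamples $(g_j,a_j,u_j)$ with $\delta=1/j$. Pick $y_j\in B_1$ with $\fint_{B_1}d_j(x,y_j)\,dx\le1/j$. Along a subsequence, $g_j\to g$ and $a_j(y_j,\cdot)\to b$ locally uniformly. Theorem \ref{comp} applies with $b_j=a_j$, and $H:=b(Dv)$ gives a contradiction for large $j$.
\end{proof}

Taking $\ep=t^{\alpha+n}$, we see that for each $t\in(0,1/2]$ there is $\delta(t)>0$ such that
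\begin{equation}\label{flat}
\text{\eqref{small} with }\delta=\delta(t)\quad\Longrightarrow\quad E_q(F;tB)\le ct^\alpha\lambda .
\end{equation}
Lemma \ref{basic}, after scaling, also gives $(\fint_{B/2}|F|^q)^{1/q}\le c(\fint_B|F|+m(B)+\kappa)$. We interpolate the $L^1$ average between $L^\gamma$ and $L^q$ and apply Lemma \ref{abs}. The result is
\begin{equation}\label{rh}
\fint_{B/2}|F|\,dx\le c(\data,\gamma)\Big[\Big(\fint_B|F|^\gamma dx\Big)^{1/\gamma}+m(B)+\kappa\Big].
\end{equation}

\section{Decay estimates in the non-degenerate regime}\label{S4}

For a ball with centre $x_0$, let $F^{\rm e}(x):=\frac12(F(x)+F(2x_0-x))$ be the even part of $F$.

\begin{prop}\label{nd}
There are $\tau,\ep_0\in(0,1/2)$ and $c$, depending only on $\data$, with the following property. Write $\zeta=(F)_B$, $E=E_q(F;B)$, $m=m(B)$ and $\omega=\omega_\sigma(B)$. Assume that $\zeta\ne0$ and
\begin{equation}\label{ndass}
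E+m+\kappa\le\ep_0|\zeta|,\qquad\omega\le\ep_0 .
\end{equation}
Then in case {\rm(A)}
\begin{equation}\label{ndA}
E_q(F;\tau B)\le\tfrac12E+c\big(m+\omega|\zeta|\big),
\end{equation}
and in case {\rm(B)}
\begin{align}
E_q(F;\tau B)&\le\tfrac12E+c\big(m+\omega^{1/q}|\zeta|\big),\label{ndB}\\
E_{1/2}(F^{\rm e};\tau B)&\le\tfrac12E_{1/2}(F^{\rm e};B)+c\big(\mo(B)+|\zeta|^{1-q}(E^q+m^q)+\omega|\zeta|\big).\label{ndW}
\end{align}
\end{prop}

Throughout this section we scale so that $B=B_1$ and $|\zeta|=g(1)=1$, and we take $\ep_0\le1/(2L)$. Choose $y\in B_1$ such that $\theta:=d(\cdot,y)$ satisfies $\fint_{B_1}\theta^\sigma\le\omega^\sigma$. Define $\xi$ by $a(y,\xi)=\zeta$. Since $|a(y,0)|\le1/2$, we have $|\xi|\approx1$. Finally set
\[
X:=|F-\zeta|,\qquad e:=\Big(\fint_{B_1}X^q\,dx\Big)^{1/q}\le2E .
\]

\subsection{Proof in case (A)}
We claim that, for suitable $\tau$, $\ep_0$ and $\delta$, the condition $m+\omega\le\delta e$ implies $E_q(F;B_\tau)\le e/4$. This suffices: if $m+\omega>\delta e$, then $E_q(F;B_\tau)\le\tau^{-n}e\le\tau^{-n}(m+\omega)/\delta$.

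Suppose the claim fails for a given $\tau$ and all $\ep_0,\delta$. We obtain counterexamples with $0<e_j\to0$ and $(m_j+\omega_j)/e_j\to0$. Define
\[
v_j:=\frac{u_j-\xi_jx}{e_j},\qquad b_j(x,z):=\frac{a_j(x,\xi_j+e_jz)-\zeta_j}{e_j},\qquad\tilde g_j(t):=c_j\,t\,\frac{g_j(1+e_jt)}{1+e_jt},
\]
where $c_j\to1$ is chosen to normalize $\tilde g_j$. Then $\tilde g_j\in\mathcal G$ and $\tilde g_j(t)\to t$. The flux $b_j(x,Dv_j)=(F_j-\zeta_j)/e_j$ is bounded in $L^1$, and the data $\mu_j/e_j$ tend to zero in total variation.

By \eqref{mon}, $b_j(x,\cdot)-b_j(x,0)$ has the growth and coercivity required for $\tilde g_j$-admissibility. Also $|b_j(x,0)|\le c\theta_j/e_j\le c/e_j$, and $\tilde G_j^*(s)\le cs^2$ for $s$ in this range. Hence $\int\tilde G_j^*(|b_j(x,0)|)\le c\omega_j^2/e_j^2\to0$.

On $\{|z|\le|\xi_j|/(2e_j)\}$ the fields $b_j(y_j,\cdot)$ are uniformly Lipschitz and strongly monotone, and they vanish at $0$. A subsequence converges to a field $b$ satisfying \eqref{asp} with $g(t)=t$, $\kappa=0$ and a constant depending only on $\data$. For bounded $z$ we have $|b_j(x,z)-b_j(y_j,z)|\le c\theta_j/e_j$, which tends to $0$ in $L^2$.

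Theorems \ref{comp} and \ref{hom} now give, along a subsequence, $\limsup_jE_q(F_j;B_\tau)/e_j\le c\tau^{\alpha}$, with $c$ and $\alpha$ depending only on $\data$. This is a contradiction if $\tau$ was fixed so that $c\tau^\alpha<1/4$. \qed

\subsection{Large deviations of the flux}
We turn to case (B), where $\sigma=1$.

\begin{lemma}\label{tail}
For every $t\in(0,1/2]$ there are $\ep_t>0$ and $c_t$, depending only on $\data$ and $t$, such that $e+m+\omega\le\ep_t$ implies
\[
\int_{B_{1/2}\cap\{X>t\}}X^q\,dx\le te^q+c_t(m^q+\omega).
\]
\end{lemma}

\begin{proof}
Let $0<\ep\le\ell<t/2$ be chosen below, and let $\delta$ correspond to $\ep$ in Proposition \ref{app}. For balls $B\subset B_1$ put
\[
\Psi(B):=\ell^{-q}\fint_BX^q\,dx+\frac2\delta\fint_B\theta\,dx+\Big(\frac{m(B)}\delta\Big)^q .
\]
If $\ep_t$ is small, then $\Psi(B(x,r))\le1$ for $x\in B_{1/2}$ and $1/40\le r\le1/2$. On the other hand, for a.e.\ $x\in B_{1/2}\cap\{X>t\}$ we have $\Psi(B(x,r))>1$ for small $r$. Among the radii $r\le1/2$ with $\Psi(B(x,r))>1$, choose one exceeding half of their supremum. Vitali's covering lemma gives disjoint balls $B^i$, of radii $r_i\le1/40$, such that the $5B^i$ cover almost all of $B_{1/2}\cap\{X>t\}$ and
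\[
\Psi(B^i)>1\ge\Psi(10B^i).
\]
Since $q<n'$, we have $|B^i|\,m(B^i)^q\le c|\mu|(B^i)^q$. Summing $|B^i|\le|B^i|\Psi(B^i)$ therefore yields
\begin{equation}\label{pack}
\sum_i|B^i|\le c\big(\ell^{-q}e^q+\delta^{-1}\omega+\delta^{-q}m^q\big).
\end{equation}

The triangle inequality for $d$ gives $\omega_1(10B^i)\le2\fint_{10B^i}\theta\le\delta$. So \eqref{small} holds on $10B^i$ with $\lambda=2$. Let $H_i$ be the map on $5B^i$ given by Proposition \ref{app}. Then $\fint_{5B^i}|H_i-\zeta|\le2\ep+2^n\ell\le c\ell$. Interpolating with the H\"older bound on $H_i$, we get
\[
\sup_{5B^i}|H_i-\zeta|\le c\ell^{\alpha/(n+\alpha)}.
\]
Fix $\ell$ so that this is at most $t/2$. Then $X\le2|F-H_i|$ on $5B^i\cap\{X>t\}$, whence $\int_{5B^i\cap\{X>t\}}X^q\le c\ep^q|B^i|$. Sum over $i$, use \eqref{pack}, and choose $\ep$ so that $c(\ep/\ell)^q\le t$.
\end{proof}

\subsection{Linearization and proof in case (B)}
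Put $B':=B_{1/32}$ and $\A:=a_z(y,\xi)$.

{\em Step 1: Lipschitz truncation.} Let $\Gamma$ be the set of Lebesgue points $x\in B'$ of $u$ such that
\[
\fint_{B(x,r)}X\,dx\le1\quad\text{and}\quad m(B(x,r))\le1\qquad\text{for all }r\le1/4 .
\]
By Vitali's lemma, and since $m\le1$ and $q<n'$,
\begin{equation}\label{bad}
|B'\setminus\Gamma|\le c\int_{B_{1/2}\cap\{X>1/2\}}X\,dx+cm^{n'}\le c\int_{B_{1/2}\cap\{X>1/2\}}X^q\,dx+cm^q .
\end{equation}
For $x\in\Gamma$ and $r\le1/4$, the rescaled form of \eqref{bas} provides $u_{x,r}\in\er^N$ with
\[
|B(x,r/2)\cap\{|u-u_{x,r}|>cr\}|\le2^{-n-2}|B(x,r/2)| .
\]
The two exceptional sets for the radii $r$ and $r/2$ cannot cover $B(x,r/4)$, so $|u_{x,r}-u_{x,r/2}|\le cr$. Also $u_{x,r}\to u(x)$ as $r\to0$. Hence $|u_{x,r}-u(x)|\le cr$. For $x,x'\in\Gamma$ and $r=4|x-x'|$, the same argument on $B(x,r/4)$ gives $|u_{x,r}-u_{x',r}|\le cr$. Thus $u$ is $c$-Lipschitz on $\Gamma$.

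Let $\tilde u$ be a $c$-Lipschitz extension of $u|_\Gamma$ to $B'$, and put $w:=\tilde u-\xi x$. Define $Y$ by
\begin{equation}\label{linid}
F-\zeta=\A Dw+Y\qquad\text{in }B' .
\end{equation}

{\em Step 2: The remainder.} Almost everywhere on $\Gamma$ we have $X\le1$, $Dw=Du-\xi$ and $|Du|\le c$. On this set \eqref{mon} gives $|Du-\xi|\le c|a(y,Du)-\zeta|\le c(X+\theta)$. By \eqref{hol}, and since $\theta\le c$,
\[
|Y|\le c\theta+c|Du-\xi|^{1+\beta}\le c\theta+cX^{1+\beta}\qquad\text{a.e.\ on }\Gamma .
\]
Outside $\Gamma$ we have $|Y|\le X+c$. Altogether
\[
|Y|\le c\theta+c\min\{X,X^{1+\beta}\}+c\,1_{B'\setminus\Gamma}.
\]
Since $q\le1+\beta$, the minimum is at most $X^q$. So \eqref{bad} gives
\begin{equation}\label{Y1}
\|Y\|_{L^1(B')}\le c(e^q+m^q+\omega).
\end{equation}
Now split $B'$ into $\{X\le t\}$ and $\{X>t\}$, and use \eqref{bad} and Lemma \ref{tail}. Provided $e+m+\omega\le\ep_t$, we obtain
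\begin{equation}\label{Yq}
\|Y\|^q_{L^q(B')}\le c(t^{\beta q}+t)e^q+c_t(m^q+\omega).
\end{equation}

{\em Step 3: Conclusion.} For $\tau\le1/128$, Lemma \ref{lin} applied to \eqref{linid} on $B'$ gives
\[
E_q(F;B_\tau)\le c\tau E+c\tau^{-n}\big(\|Y\|_{L^q(B')}+m\big).
\]
Taking even parts in \eqref{linid} gives $F^{\rm e}-\zeta=\A Dw^{\rm o}+Y^{\rm e}$, where ${\rm o}$ denotes the odd part. The measure $\nu:=-\divo F^{\rm e}$ acts by $\int\varphi\cdot d\nu=\int\varphi^{\rm o}\cdot d\mu$, so $\|\nu\|_*\le\mo(B_1)$. Lemma \ref{lin} therefore also gives
\[
E_{1/2}(F^{\rm e};B_\tau)\le c\tau E_{1/2}(F^{\rm e};B_1)+c\tau^{-2n}\big(\|Y\|_{L^1(B')}+\mo(B_1)\big).
\]
Fix $\tau$ so that $c\tau\le1/4$ in both inequalities. Then \eqref{Y1} yields \eqref{ndW}. Choosing $t$ small in \eqref{Yq}, and then $\ep_0\le\ep_t/4$, yields \eqref{ndB}. \qed

\section{Proof of the main estimates}\label{S5}

All balls $B_r$ are now centred at $x_0$. We write $\bD[\vr,R]$ and $\bQ[\vr,R]$ for the quantities obtained by integrating over $(\vr,R)$ instead of $(0,R)$.

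\subsection{The iteration}

\begin{prop}\label{iter}
For every $\ep\in(0,1)$ there are $\delta,\tau_*\in(0,1)$, depending only on $\data$ and $\ep$, with the following property. Let $\lambda>0$ and $0<\vr\le\tau_*R$, and assume
\[
\sup_{\vr\le r\le R}\fint_{B_r}|F|\,dx\le\lambda,\qquad\kappa+\bQ[\vr,R]\le\delta\lambda,\qquad\bD[\vr,R]\le\delta .
\]
Then $\fint_{B_r}|F-(F)_{B_{r'}}|\,dx\le\ep\lambda$ for all $r,r'\in[\vr,\tau_*R]$.
\end{prop}

\begin{proof}
{\em Step 1: Basic geometric sequence.} Take $\tau$ from Proposition \ref{nd}. Let $r_j:=\tau^jR/2$, and let $J$ be the last index with $r_J\ge\vr$. Denote by $\zeta_j$, $E_j$, $W_j$, $m_j$, $m^{\rm o}_j$, $\omega_j$ the values on $B=B_{r_j}$ of
\[
(F)_B,\quad E_q(F;B),\quad E_{1/2}(F^{\rm e};B),\quad m(B),\quad\mo(B),\quad\omega_\sigma(B).
\]
Each of the last three is at most $c$ times its value at any radius in $(r_j,2r_j)$, and these intervals are disjoint. So, summing over $0\le j\le J$,
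\begin{equation}\label{sums}
\sum\omega_j\le c\delta,\qquad\sum m_j^{\rm o}+\Big(\sum m_j^q\Big)^{1/q}\le c\delta\lambda,
\end{equation}
and in case (A) also $\sum m_j\le c\delta\lambda$.

Let $\ep_1\in(0,1)$ be small, depending on $\ep$ and $\data$. By \eqref{flat} we can choose $l\in\mathbb N$, and then $\delta\le\ep_1$, such that
\begin{equation}\label{Esmall}
E_j\le\ep_1\lambda\qquad\text{for }l\le j\le J .
\end{equation}
Put $\tau_*:=\tau^l/2$. We require $2\tau^{-n}\ep_1\le\ep/16$. Then
\begin{equation}\label{step}
\fint_{B_r}|F-\zeta_j|\,dx\le\ep\lambda/16\qquad\text{for }r_{j+1}\le r\le r_j,\ \ l\le j\le J .
\end{equation}

{\em Step 2: Runs of non-degenerate scales.} Call $j\in[l,J]$ {\em large} if $|\zeta_j|\ge\ep\lambda/8$. For small $\ep_1$, condition \eqref{ndass} holds at every large index. Also $|\zeta_j|\le\lambda$ for all $j\le J$. We claim that, for $l\le i<k\le J$,
\begin{equation}\label{drift}
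\text{all $j\in[i,k)$ are large}\quad\Longrightarrow\quad|\zeta_k-\zeta_i|\le\ep\lambda/16 .
\end{equation}
In case (A), summing \eqref{ndA} and using \eqref{sums} and \eqref{Esmall} gives $\sum_{j=i}^kE_j\le c\ep_1\lambda$. Since $|\zeta_{j+1}-\zeta_j|\le cE_j$, the claim follows for small $\ep_1$.

In case (B), \eqref{ndB} gives $E_{j+1}^q\le\frac12E_j^q+c(m_j^q+\omega_j\lambda^q)$, and hence $\sum_{j=i}^kE_j^q\le c\ep_1\lambda^q$. We insert this in the sum of the inequalities \eqref{ndW}. As $W_i\le E_i$, we obtain
\[
\sum_{j=i}^kW_j\le2W_i+c\sum_{j=i}^{k-1}\Big(m_j^{\rm o}+(\ep\lambda)^{1-q}(E_j^q+m_j^q)+\omega_j\lambda\Big)\le c\ep^{1-q}\ep_1\lambda .
\]
Let $\zeta_j'$ attain the infimum defining $W_j$. The quasi-triangle inequality in $L^{1/2}$ gives $|\zeta'_{j+1}-\zeta_j'|\le c(W_j+W_{j+1})$ and $|\zeta_j'-\zeta_j|\le cE_j$. Thus $|\zeta_k-\zeta_i|\le c\ep^{1-q}\ep_1\lambda$, and \eqref{drift} again follows for small $\ep_1$.

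{\em Step 3: Conclusion.} Let $l\le i<k\le J$. Suppose some index in $[i,k)$ is not large. Using the first such index and \eqref{drift}, we get $|\zeta_i|\le\ep\lambda/8+\ep\lambda/16$. Using the last one, together with \eqref{step} and \eqref{drift}, we get $|\zeta_k|\le\ep\lambda/8+\ep\lambda/8$. So in all cases $|\zeta_k-\zeta_i|\le\ep\lambda/2$. Together with \eqref{step}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2} for energy solutions]
Take $\delta$ and $\tau_*$ from Proposition \ref{iter} with $\ep=1/4$, and put $K:=\max\{4\tau_*^{-n},1/\delta\}$. We first show that, for $\vr<R'\le R$,
\begin{equation}\label{one}
\bD[\vr,R']\le\delta\quad\Longrightarrow\quad\fint_{B_\vr}|F|\,dx\le\lambda:=K\Big(\fint_{B_{R'}}|F|\,dx+\kappa+\bQ[\vr,R']\Big).
\end{equation}
We may assume $\lambda>0$. The function $r\mapsto\fint_{B_r}|F|$ is continuous, and it is at most $\lambda/4$ on $[\tau_*R',R']$. If \eqref{one} fails, there is a largest $r\in(\vr,\tau_*R')$ at which it equals $\lambda$. Proposition \ref{iter} on $[r,R']$ then gives
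\[
\lambda=\fint_{B_r}|F|\,dx\le|(F)_{B_{\tau_*R'}}|+\lambda/4\le\lambda/2,
\]
a contradiction.

Now assume $\bD(x_0,R)<\infty$. Split $[\vr,R/4]$ into $k\le1+\bD(x_0,R)/\delta$ intervals, on each of which \eqref{one} applies. We get
\[
\fint_{B_\vr}|F|\,dx\le(2K)^k\Big(\fint_{B_{R/4}}|F|\,dx+\kappa+\bQ(x_0,R)\Big).
\]
Finally apply \eqref{rh} on $B_{R/2}$, and note that $R^{1-n}|\mu|(\overline B_{R/2})\le c\,\bQ(x_0,R)$. This proves \eqref{main}, with $\bQ$ in place of $\bI$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} for energy solutions]
By Theorems \ref{T1} and \ref{T2}, the averages $\fint_{B_r}|F|$ are bounded by some $\lambda>0$ for all small $r$. Given $\ep$, the hypotheses of Proposition \ref{iter} hold for some small $R$ and every $\vr$. Hence $(F)_{B_r}$ converges as $r\to0$, and $x_0$ is a Lebesgue point. Under the uniform assumption, $\lambda$ and $R$ can be chosen locally uniformly in $x_0$. The continuous functions $x\mapsto(F)_{B(x,r)}$ then converge locally uniformly.
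\end{proof}

\subsection{The case without coefficients}

\begin{proof}[Proof of Theorem \ref{T4} for energy solutions]
Subtracting $a(0)$, we may take $\kappa=0$. Moreover $\omega_\sigma=0$.

{\em Step 1: Decay in $L^q$.} Choose $\tau'\le1/2$ so that $c(\tau')^\alpha\le\ep_0/8$ in \eqref{flat}, and let $\delta=\delta(\tau')$. We claim that for every ball $B$ there is $t\in\{\tau,\tau'\}$ such that, with $E=E_q(F;B)$,
\[
E_q(F;tB)\le\tfrac12E+cm(B).
\]
This is trivial if $m(B)\ge\delta E$, so assume the contrary. If $2E\le\ep_0|(F)_B|$, use Proposition \ref{nd}. Otherwise $\fint_B|F|\le\lambda:=4E/\ep_0$, and we use \eqref{flat}.

Iterating the claim gives radii $r_j$, with $r_0=R$ and $r_{j+1}/r_j\in\{\tau,\tau'\}$, such that $E_q(F;B_{r_j})\le2^{-j}E_q(F;B_R)+c(R/r_j)^{n-1}m(B_R)$. Hence, for some $\alpha_0\equiv\alpha_0(\data)\in(0,1)$,
\begin{equation}\label{decq}
E_q(F;B_\vr)\le c(\vr/R)^{\alpha_0}E_q(F;B_R)+c(R/\vr)^{n-1}m(B_R).
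\end{equation}

{\em Step 2: From $L^q$ to $L^1$.} Fix $\zeta\in\M$, a ball $B$ of radius $r$, and $t\in(0,1/2)$. Cover $B/2$ by balls $B(x_i,tr)$, with $x_i\in B/2$ and with bounded overlap. By \eqref{decq} on $B(x_i,r/2)$,
\[
\Big(\fint_{B(x_i,tr)}|F-\zeta|^q\Big)^{1/q}\le ct^{\alpha_0}\Big(\fint_B|F-\zeta|^q\Big)^{1/q}+c_t\Big(\fint_B|F-\zeta|+m(B)\Big).
\]
The same bound then holds for the $L^q$ average over $B/2$. For small $t$, Lemma \ref{abs} gives $E_q(F;B/2)\le cE_1(F;B)+cm(B)$. Together with \eqref{decq}, this proves \eqref{decay}.

{\em Step 3: Summation.} Fix $t\le1/2$ with $ct^{\alpha_0}\le1/2$ in \eqref{decay}, and sum over the radii $t^jR/2$. We obtain $\sum_jE_1(F;B_{t^jR/2})\le cE_1(F;B_R)+c\,\bI(x_0,R)$. This gives both the Lebesgue property and \eqref{osc}.
\end{proof}

\section{Very weak solutions}\label{S6}

Let $u$ be a SOLA, with approximating fluxes $F_k$ and data $\mu_k$, and fix $0<\vr<R$ with $B_R\Subset\Omega$. By \eqref{sola}, $-\divo F=\mu$, and $\fint_{B_r}|F_k-F|\to0$ uniformly for $r\in[\vr,R]$. For a.e.\ $r$ we have $|\mu|(\partial B_r)=0$, and hence $\limsup_k|\mu_k|(B_r)\le|\mu|(B_r)$. The quantity $\mo(B_r)$ changes by at most $c\fint_{B_r}|F_k-F|$ when $\mu$ is replaced by $\mu_k$. On $[\vr,R]$ all these quantities are uniformly bounded for large $k$. With obvious notation, Fatou's lemma therefore gives
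\[
\limsup_k\bQ_k[\vr,R]\le\bQ[\vr,R].
\]

If $u$ satisfies the hypotheses of Proposition \ref{iter}, then for large $k$ so does $u_k$, with $2\lambda$ in place of $\lambda$. Thus Proposition \ref{iter} holds for $u$, after renaming $\ep$. Inequalities \eqref{rh} and \eqref{decay} pass to the limit with $|\mu|$ evaluated on closed balls. In \eqref{decay} we recover the open ball by applying the inequality with radii $R'\uparrow R$.

The proofs of Theorems \ref{T1}--\ref{T3}, and Step 3 in the proof of Theorem \ref{T4}, use only these three facts. So all four theorems hold for SOLA. \qed

\section{Examples}\label{S7}

\begin{remark}[Sharpness of the condition on the coefficients]\label{R1}
We use a classical type of radial example. Let $N=1$, let $\epsilon\colon(0,1)\to[0,1/2]$ be measurable, and put
\[
a(x,z):=z-\epsilon(|x|)\big(z-\langle z,x\rangle x/|x|^2\big).
\]
This field falls under (B), with $g(t)=t$ and $\kappa=0$. The interval $[0,1/2]$ is forward invariant for the equation
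\[
r\psi'=(n-1)\epsilon-n\psi+\psi^2 .
\]
Letting the initial radius tend to $0$, we find a solution $\psi\colon(0,1]\to[0,1/2]$. A direct computation shows that $u(x):=x_1\exp\big(\int_{|x|}^1\psi\,dr/r\big)$ solves \eqref{eq} with $\mu=0$ away from the origin. Moreover
\[
\tfrac12\exp\Big(\int_{|x|}^1\psi\,\frac{dr}r\Big)\le|Du(x)|\le|x|^{-1/2},
\]
so $u$ is an energy solution in $B_1$.

Integrating the equation for $\psi$ gives $n\int_\vr^1\psi\,dr/r\ge(n-1)\int_\vr^1\epsilon\,dr/r-1/2$. Also $\omega_1(B_r)\le2\fint_{B_r}\epsilon(|x|)\,dx$, so that $\bD[\vr,1]\le1+2\int_\vr^1\epsilon\,dr/r$. Hence
\[
|Du(x)|\ge c^{-1}\exp\big(\bD[|x|,1]/c\big).
\]
The exponential factor in \eqref{main} is therefore of the right form, and in this family $Du$ is unbounded as soon as $\bD(0,1)=\infty$.

Now take $\epsilon=1/2$ on the intervals $(2^{-j},2^{-j}(1+1/j))$, $j\ge1$, and $\epsilon=0$ elsewhere. Then $|Du(x)|\to\infty$ as $x\to0$, although $\omega_s(B_{2^{-j}})\le c_sj^{-1/s}$ is summable for every $s<1$. So $\sigma=1$ cannot be lowered.
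\end{remark}

\begin{remark}[$\bP$ is strictly smaller than $\bI$]\label{R2}
Let $\ell(r):=\log(1/r)$, and let $\mu$ have density $f(x)=1/(|x|\ell(|x|))$ near the origin. Then $\bI(0,R)=\infty$. Consider $B=B(x_0,\vr)$, with $|x_0|$ and $\vr$ small. If $\vr\le|x_0|/2$, then $m(B)\le c\vr/(|x_0|\ell(|x_0|))$. If $\vr>|x_0|/2$, then $m(B)\le c/\ell(\vr)$. In the latter case, for $\varphi$ as in the definition of $\mo$, the evenness of $f$ gives
\[
\int\varphi f\,dx=\int\big(\varphi(x)-\varphi(x+x_0)\big)f(x)\,dx\le c|x_0|\,\vr^{n-1}/\ell(\vr),
\]
so $\mo(B)\le c|x_0|/(\vr\,\ell(\vr))$. Since $q>1$, it follows that $\bP(\cdot,R)\to0$ uniformly near the origin as $R\to0$. By Theorem \ref{T3}, for every $p>1$ every SOLA to $-\Delta_pu=f$ has a continuous gradient near the origin, although the Riesz potential of $f$ is infinite there.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi, N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).
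\bibitem{AKM} B. Avelin, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on--Zygmund theory in the limiting case}, Arch. Ration. Mech. Anal. 227 (2018).
\bibitem{Ba} P. Baroni, \emph{Riesz potential estimates for a general class of quasilinear equations}, Calc. Var. PDE 53 (2015).
\bibitem{BG} L. Boccardo, T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem{BCDKS} D. Breit, A. Cianchi, L. Diening, T. Kuusi, S. Schwarzacher, \emph{Pointwise Calder\'on--Zygmund gradient estimates for the $p$-Laplace system}, J. Math. Pures Appl. 114 (2018).
\bibitem{CP} L. Caffarelli, I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998).
\bibitem{CKW} I. Chlebicka, M. Kim, M. Weidner, \emph{Gradient Riesz potential estimates for a general class of measure data quasilinear systems}, arXiv:2307.15525.
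\bibitem{DKM} C. De Filippis, T. Kuusi, G. Mingione, \emph{Nonlinear Calder\'on--Zygmund theorems}, arXiv:2612.00590.
\bibitem{DE} L. Diening, F. Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008).
\bibitem{DSV} L. Diening, B. Stroffolini, A. Verde, \emph{Everywhere regularity of functionals with $\varphi$-growth}, Manuscripta Math. 129 (2009).
\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, \emph{Non-linear elliptic systems with measure-valued right hand side}, Math. Z. 226 (1997).
\bibitem{DK} H. Dong, S. Kim, \emph{On $C^1$, $C^2$, and weak type-$(1,1)$ estimates for linear elliptic operators}, Comm. PDE 42 (2017).
\bibitem{DZ} H. Dong, H. Zhu, \emph{Gradient estimates for singular $p$-Laplace type equations with measure data}, J. Eur. Math. Soc. 26 (2024).
\bibitem{DM} F. Duzaar, G. Mingione, \emph{Gradient estimates via non-linear potentials}, Amer. J. Math. 133 (2011).
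\bibitem{DM2} F. Duzaar, G. Mingione, \emph{Gradient estimates via linear and nonlinear potentials}, J. Funct. Anal. 259 (2010).
\bibitem{GM} M. Giaquinta, G. Modica, \emph{Non linear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982).
\bibitem{HLO} P. H\"ast\"o, M. Lee, J. Ok, \emph{Mean oscillation conditions for nonlinear equation and regularity results}, preprint, 2025.
\bibitem{KM13} T. Kuusi, G. Mingione, \emph{Linear potentials in nonlinear potential theory}, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{KM14} T. Kuusi, G. Mingione, \emph{Guide to nonlinear potential estimates}, Bull. Math. Sci. 4 (2014).
\bibitem{KM18} T. Kuusi, G. Mingione, \emph{Vectorial nonlinear potential theory}, J. Eur. Math. Soc. 20 (2018).
\bibitem{LO} S. Lee, J. Ok, \emph{Gradient continuity for $p$-Laplacian obstacle problems under mean oscillation conditions}, arXiv:2607.07018.
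\bibitem{LZ} Y. Li, C. Zhang, \emph{Gradient estimates for nonlinear elliptic equations with Orlicz growth and measure data}, arXiv:2603.09087.
\bibitem{Li} G. M. Lieberman, \emph{The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations}, Comm. PDE 16 (1991).
\bibitem{MM} V. Maz'ya, R. McOwen, \emph{Differentiability of solutions to second-order elliptic equations via dynamical systems}, J. Differential Equations 250 (2011).
\bibitem{Mi} G. Mingione, \emph{Gradient potential estimates}, J. Eur. Math. Soc. 13 (2011).
\bibitem{NP} Q.-H. Nguyen, N. C. Phuc, \emph{A comparison estimate for singular $p$-Laplace equations and its consequences}, Arch. Ration. Mech. Anal. 247 (2023).
\bibitem{XZ} L. Xu, Y. Zhao, \emph{Gradient continuity estimates for elliptic equations of singular $p$-Laplace type with measure data}, arXiv:2507.15029.
\end{thebibliography}

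\end{document}
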